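# Basepoint-freeness thresholds of all abelian surfaces, and interpolating lattices in ℂ²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a formula for the basepoint-freeness threshold of every polarized complex abelian surface. We then extend it to every Kähler class on every two-dimensional complex torus. The extension characterizes all interpolating lattices for the Fock space on $\mathbb C^2$, and hence all lattices in $\mathbb R^4$ that generate a Gaussian Gabor frame.

## 1. Results

Let $X=V/\Lambda$ be a two-dimensional complex torus. We identify $H^2(X,\mathbb R)$ with the alternating forms on $V$. A real $(1,1)$-class has the form $\omega=\operatorname{Im}H$ with $H$ Hermitian, and we put $|v|_\omega^2=H(v,v)$. The class is *Kähler* if $H>0$ and *nef* if $H\ge0$. Put $\chi(\omega)=\omega^2/2$. For Kähler $\omega$, this is the covolume of $\Lambda$.

For a polarization $n$, the *basepoint-freeness threshold* of Jiang–Pareschi [JP] is
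$$\beta(X,n)=\inf\{t\in\mathbb Q: h^1_{\mathcal I_o,n}(t)=0\},$$
where $h^1_{\mathcal I_o,n}$ is the cohomological rank function of the ideal of the origin.

We say that $\Lambda$ is *interpolating for* a Kähler class $\omega$ if the following holds. Whenever $\sum_\Lambda|a_\lambda|^2e^{-\pi|\lambda|_\omega^2}<\infty$, there is an entire function $F$ with $F(\lambda)=a_\lambda$ and $\int_V|F|^2e^{-\pi|v|_\omega^2}<\infty$. Lemmas 2.1 and 2.2 show that
$$\beta(X,n)=\inf\{t>0:\Lambda\text{ is interpolating for }tn\}.$$
So interpolation extends the threshold problem to irrational classes and non-algebraic tori.

### Previous results

Suppose $l$ has type $(1,d)$ and $2d\mid l\cdot D$ for all divisors $D$. Rojas [R], building on Lahoz–Rojas [LR], computed $\beta(X,l)$ for square $d$ and reduced it to two possible values otherwise. For nonsquare $d$, Ito [I] used a bound of Alvarado–Pareschi [AP] to prove $\beta(X,l)=2y_0/(x_0-1)$. Here $(x_0,y_0)$ is the minimal solution of $x^2-4dy^2=1$.

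Ito also computed $\beta(X,n)$ when $x_0^2n^2\ge2y_0^2(l\cdot n)^2$, weakened the hypothesis on $l$ for $d\le6$, and found an irrational threshold of type $(1,17)$.

The preprint [P] proves that cohomological rank functions on abelian surfaces are piecewise polynomial, with rational or quadratic break points. It also discusses $\beta$. I have seen only excerpts of it, so I cannot exclude overlap with Theorem A or Corollary D.

In dimension one, a lattice is interpolating exactly when its covolume exceeds $1$ (Lyubarskii, Seip, Wallstén; see [SW]). In dimension two this condition is necessary but not sufficient. Special families are treated in [PR, GL, RUZ]. Luef–Wang [LW] proved that covolume $>2$ suffices if $X$ contains no curve. Their Problem A asks for a necessary and sufficient covolume criterion valid for almost all lattices.

### New results

A *Pell pair* $(r,D)$ consists of an integer $r\ge0$ and a nonzero nef class $D\in\operatorname{NS}(X)$ with $D^2=2r(r+1)$. For Kähler $\omega$, put
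$$m_\omega(r,D)=\frac{D\cdot\omega+\sqrt{(D\cdot\omega)^2-D^2\,\omega^2}}{2(r+1)},$$
$$m(\omega)=\min\Big(\{\sqrt{\chi(\omega)}\}\cup\{m_\omega(r,D):(r,D)\text{ a Pell pair}\}\Big).$$

**Theorem A.** *For every polarized complex abelian surface, $\beta(X,n)=1/m(n)$.*

**Theorem B.** *Let $V/\Lambda$ be any two-dimensional complex torus and $\omega$ any Kähler class. Then $\Lambda$ is interpolating for $\omega$ if and only if $m(\omega)>1$.*

Theorem B is the main result, and it contains Theorem A. The Gaussian $e^{-\pi|t|^2}$ generates a Gabor frame over a lattice $\Delta\subset\mathbb R^4=\mathbb C^2$ exactly when the symplectic dual $\Delta^\circ$ is interpolating for the standard form $\omega$ [LW, Proposition 1.1]. This gives the following.

**Corollary C.** *The Gaussian Gabor system over $\Delta$ is a frame for $L^2(\mathbb R^2)$ if and only if $m(\omega)>1$ on $\mathbb C^2/\Delta^\circ$. If this torus contains no curve, as is the case for almost every $\Delta$, the condition is $\operatorname{covol}(\Delta)<1$.*

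This answers Problem A of [LW] in dimension two.

**Corollary D.** *If $\chi(n)\le12$, then $\beta(X,n)$ is rational. There is a polarized abelian surface of type $(1,13)$ with $\beta=(9-\sqrt3)/26$.*

### Elementary properties of $m$

Write $\chi=\chi(\omega)$, and let $0\le d_1\le d_2$ be the eigenvalues of $D$ relative to $\omega$. Then
$$\chi d_1d_2=r(r+1),\qquad \chi(d_1+d_2)=D\cdot\omega,\qquad m_\omega(r,D)=\frac{\chi d_2}{r+1}.\tag{1.1}$$
Thus $m_\omega(0,D)=D\cdot\omega$. For $r\ge1$ we have $m_\omega(r,D)=r/d_1$. This is $\le1$ exactly when $D/r-\omega$ is nef, and $<1$ exactly when $D/r-\omega$ is Kähler.

The number $m_\omega(r,D)$ is the larger root of $(r+1)x^2-(D\cdot\omega)x+r\chi$. Hence
$$m_\omega(r,D)\ge\sqrt{\tfrac{r}{r+1}\chi},\qquad m_\omega(r,D)<\sqrt\chi\iff D\cdot\omega<(2r+1)\sqrt\chi .\tag{1.2}$$
There are finitely many nef integral classes of bounded degree, so the minimum defining $m(\omega)$ exists.

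For a polarization $n$ with $\chi(n)=d$, the only pairs that matter are those with
$$0\le \delta:=(D\cdot n)^2-4dr(r+1)<d.\tag{1.3}$$
If $n=l$ satisfies the hypothesis of Rojas and Ito, then $4d\mid\delta$. So $\delta=0$ and $D=yl$, which recovers their Pell equation.

**Sources of ideas.** Decompositions into two isotropic Mukai vectors go back to Mukai and Yanagida–Yoshioka [YY], and were used for $\beta$ in [LR, R, I]. The obstruction in Proposition 2.4 is that of [AP]. Formula (2.1) is a form of the Zibulski–Zeevi representation. Passing to a limit through determinant bounds is modelled on Lück's approximation theorem [Lü].

## 2. The Gram operator

Define unitaries on $\ell^2(\Lambda)$ by $u_\lambda e_{\lambda'}=e^{\pi i\omega(\lambda,\lambda')}e_{\lambda+\lambda'}$. They generate a $C^*$-algebra $\mathcal A_\omega$. Its weak closure has the faithful trace $\operatorname{tr}a=\langle ae_0,e_0\rangle$. Put
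$$\gamma_\omega(\lambda)=e^{-\pi|\lambda|_\omega^2/2},\qquad \Gamma_\omega=\sum_\lambda\gamma_\omega(\lambda)u_\lambda .$$
This is the Gram matrix of the normalized Fock reproducing kernels at the points of $\Lambda$. So $\Gamma_\omega\ge0$, and $\Lambda$ is interpolating exactly when $\Gamma_\omega$ is invertible.

Let $\nu_\omega$ be the spectral measure of $\Gamma_\omega$ with respect to $\operatorname{tr}$. Writing $J$ for the complex structure, put
$$L(J,\omega)=\int\log t\,d\nu_\omega(t)\in[-\infty,0].$$
The upper bound holds because $\operatorname{tr}\Gamma_\omega=1$. The moments of $\nu_\omega$ are continuous in $(J,\omega)$, and its support is locally uniformly bounded. Hence $L=\inf_{\varepsilon>0}\int\log(t+\varepsilon)\,d\nu_\omega$ is upper semicontinuous.

**Lemma 2.1.** *Let $\omega,\omega'$ be Kähler, put $\eta=\omega-\omega'$, and suppose $\Gamma_\omega$ is not invertible.*

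1. *If $\eta$ is nef, then $\Gamma_{\omega'}$ is not invertible.*
2. *If $\eta$ is Kähler, then $\nu_{\omega'}(\{0\})>0$.*

*Proof.* (1) The matrix $\Gamma_\omega$ is the entrywise product of $\Gamma_{\omega'}$ and $\Gamma_\eta$. The latter is positive semidefinite with unit diagonal. By Schur's product theorem, $\Gamma_{\omega'}\ge\varepsilon$ implies $\Gamma_\omega\ge\varepsilon$.

(2) Choose a state $\varphi$ on $\mathcal A_\omega$ with $\varphi(\Gamma_\omega)=0$. Tensor its GNS representation with the Fock representation of multiplier $e^{-\pi i\eta}$. This shows that $u_\lambda\mapsto\psi(\lambda):=\varphi(u_\lambda)\gamma_\eta(\lambda)$ is a positive functional on the twisted group algebra for $\omega'$.

Since $\psi$ is summable, this functional is $a\mapsto\operatorname{tr}(\Psi a)$, where $\Psi=\sum\psi(-\lambda)u_\lambda\in\mathcal A_{\omega'}$. Thus $\Psi\ge0$ and $\operatorname{tr}\Psi=1$. Moreover
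$$\operatorname{tr}(\Psi\Gamma_{\omega'})=\sum\psi(\lambda)\gamma_{\omega'}(\lambda)=\varphi(\Gamma_\omega)=0.$$
So $\Gamma_{\omega'}\Psi=0$, and $\Gamma_{\omega'}$ has a nonzero kernel. ∎

We use the following facts on semihomogeneous bundles [Mu]. The *slope* of a bundle is $c_1/\operatorname{rk}$.

* **(M1)** For each rational Kähler class $\xi$ there is a simple semihomogeneous bundle $G$ of slope $\xi$. Writing $\rho$ for its rank, the vector $\operatorname{ch}G=\rho(1,\xi,\chi(\xi))$ is primitive. Every semihomogeneous bundle with this Chern character is a translate of $G$. Non-isomorphic translates have $R\!\operatorname{Hom}=0$.
* **(M2)** After an isogeny, a semihomogeneous bundle is an iterated extension of line bundles with the same slope. So it has a nonzero section only if its slope is nef, and it has no higher cohomology if its slope is Kähler.

Write $\xi=\operatorname{Im}H$. By [Ma], $G$ is given by a factor of automorphy $e^{\pi H(x,\lambda)+\pi|\lambda|^2/2}\sigma(\lambda)$, where $\sigma:\Lambda\to U(\rho)$ is a projective representation with multiplier $e^{\pi i\xi}$. Give $G$ the metric $e^{-\pi|x|^2}$. Let $\operatorname{ev}_x:H^0(G)\to G_x$ be evaluation, and put $B(x)=\operatorname{ev}_x\operatorname{ev}_x^*$. Folding the reproducing formula $F(x)=\int_Ve^{\pi H(x,y)-\pi|y|^2}F(y)\,dy$ onto a fundamental domain gives
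$$B(x)=\sum_\lambda\gamma_\xi(\lambda)\,e^{2\pi i\xi(x,\lambda)}\sigma(\lambda).\tag{2.1}$$

**Lemma 2.2.** *The measure $\nu_\xi$ is the average over $x\in X$ of the normalized eigenvalue distributions of $B(x)$. Consequently $\Gamma_\xi$ is invertible exactly when $G$ is globally generated, and $\rho\,\nu_\xi(\{0\})$ is the generic dimension of $\operatorname{coker}\operatorname{ev}_x$.*

*Proof.* By (2.1), $B(x)$ is the image of $\Gamma_\xi$ under the representation $u_\lambda\mapsto e^{2\pi i\xi(x,\lambda)}\sigma(\lambda)$. The mean over $x\in V$ of the normalized traces of these representations is $\operatorname{tr}$. So the two measures have the same moments. Since $\operatorname{tr}$ is faithful, $\operatorname{spec}\Gamma_\xi=\operatorname{supp}\nu_\xi=\bigcup_x\operatorname{spec}B(x)$. ∎

For $\xi=tn$, one has $h^1_{\mathcal I_o,n}(t)=h^1(\mathcal I_x\otimes G)/\rho$ for general $x$ [AP]. Therefore
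$$h^1_{\mathcal I_o,n}(t)=\nu_{tn}(\{0\})\qquad(t\in\mathbb Q_{>0}).\tag{2.2}$$

Lemma 2.2 and the next lemma also hold in dimension one, with the same proofs.

**Lemma 2.3.** *Suppose $\xi$ is rational, and $X$ has volume $1$ and diameter at most $R$. Then*
$$0\le\frac1\rho\log\int_X\det B-L(J,\xi)\le C(R),$$
*where $C(R)$ does not depend on $\rho$.*

*Proof.* Put $\phi=\rho^{-1}\log\det B$, so that $L=\int_X\phi$. We assume $\det B\not\equiv0$; otherwise both terms are $-\infty$, and the statement is to be read in that sense. The first inequality is Jensen's.

Since $h^0(G)=\rho$, the function $\phi+\pi|x|^2$ is plurisubharmonic. Apply the submean inequality on the ball $\mathbb B$ of radius $R$ about a maximum point of $\phi$. This ball contains a fundamental domain, so
$$L-\max\phi\ge\int_{\mathbb B}(\phi-\max\phi)\ge-\pi R^2\operatorname{vol}\mathbb B.$$
Finally, $\rho^{-1}\log\int\det B\le\max\phi$. ∎

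**Proposition 2.4.** *If $m(\omega)\le1$, then $\Gamma_\omega$ is not invertible.*

*Proof.* In every dimension, an interpolating lattice has covolume $>1$. This is the density and Balian–Low theorem ([AFK]; see [LW, §2]). It settles the case $\chi(\omega)\le1$. Now suppose $m_\omega(r,D)\le1$.

If $r=0$, then $D$ is a positive multiple of an elliptic curve, whose lattice has covolume at most $D\cdot\omega\le1$. Its Gram matrix is a non-invertible principal submatrix of the positive operator $\Gamma_\omega$.

If $r\ge1$, put $\xi=D/r$, so that $\xi-\omega$ is nef. By (M1), $\operatorname{ch}G=(r,D,r+1)$. If $G$ were globally generated, the kernel of $\mathcal O^{r+1}\to G$ would be a line bundle with Chern character $(1,-D,-r-1)$. This is impossible because $D^2>0$. Apply Lemmas 2.2 and 2.1(1). ∎

## 3. Kernels and cokernels

Let $Y$ be an abelian surface. We consider coherent sheaves on $Y$ twisted by a fixed cocycle $\alpha$ with values in roots of unity, possibly trivial. Write $e(S)=\dim\operatorname{Ext}^1(S,S)$. Every bounded complex $P$ satisfies Mukai's inequality (see [BM]):
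$$\sum_i e(\mathcal H^iP)\le e(P).\tag{3.1}$$
Indeed, the spectral sequence $E_2^{p,q}=\bigoplus_i\operatorname{Ext}^p(\mathcal H^i,\mathcal H^{i+q})$ is concentrated in $0\le p\le2$, so $E_2^{1,0}$ survives.

If $S$ has positive rank, the trace splits $H^1(\mathcal O_Y)\to\operatorname{Ext}^1(S,S)$, so $e(S)\ge2$. Call $S$ *minimal* if it has positive rank and $e(S)=2$.

Since $\Omega^1_Y$ is trivial, the Atiyah class of a minimal sheaf is scalar. So $S$ locally has a connection and is locally free, and $\operatorname{ch}S=\operatorname{rk}S\cdot e^{\mu(S)}$, where $\mu(S)$ is its slope. In particular $\chi(S,S)=0$. If $S,S'$ are minimal, then $S^\vee\otimes S'$ is an untwisted bundle with scalar Atiyah class. It is therefore semihomogeneous, and (M2) applies to it.

Call $(U,W)$ a *basic pair* if $U,W$ are minimal, $\mu(W)-\mu(U)$ is Kähler, and $\chi(U,W)=1$.

**Lemma 3.1.** *Let $(U,W)$ be basic. Suppose $f:U\to W$ is nonzero, and its kernel $K$ and cokernel $Q$ have positive rank. Then $(K,Q)$ is basic, and $\mu(U)-\mu(K)$ is nef.*

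*Proof.* We have $R\!\operatorname{Hom}(U,W)=\mathbb Cf$ and $R\!\operatorname{Hom}(W,U)=\mathbb C[-2]$. Let $P=[U\to W]$. In the spectral sequence of this two-term complex, the contributions to $\operatorname{Ext}^1(P,P)$ are
$$\operatorname{Hom}(U,W),\qquad \operatorname{Ext}^1(U,U)\oplus\operatorname{Ext}^1(W,W),\qquad \operatorname{Ext}^2(W,U).$$
The first is killed by the surjection $\operatorname{Hom}(U,U)\to\operatorname{Hom}(U,W)$. The last injects into $\operatorname{Ext}^2(U,U)$ by the Serre dual map. So $e(P)\le4$, and (3.1) shows that $K$ and $Q$ are minimal.

By (M2), $\mu(U)-\mu(K)$ and $\mu(Q)-\mu(W)$ are nef. Hence $\mu(Q)-\mu(K)$ is Kähler. Finally, $-2\chi(K,Q)=\chi(P,P)=-2\chi(U,W)$. ∎

Now let $\xi$ and $G$ be as in §2, and put $Y=X/\{x:t_x^*G\cong G\}$. Explicitly, $Y=V/(\Lambda+\Lambda^\vee)$, where $\Lambda^\vee$ is the $\xi$-dual lattice. The translates of $G$ form a twisted universal family on $X\times Y$. By (M1) and the twisted Bondal–Orlov–Bridgeland criterion [C], it gives an equivalence $\Phi:D^b(X)\to D^b(Y,\alpha)$.

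Applying $\Phi$ to $\mathcal O_X\to\mathbb C_o$ gives a nonzero map of twisted bundles $f:U\to W$. Its pullback to $X$ is $\operatorname{ev}:H^0(G)\otimes\mathcal O_X\to G$. The pair $(U,W)$ is basic, because $e(\mathcal O_X)=e(\mathbb C_o)=2$ and $R\!\operatorname{Hom}(\mathcal O_X,\mathbb C_o)=\mathbb C$.

**Lemma 3.2.** *Suppose $(K,Q)$ arises from this $(U,W)$ by one or more applications of Lemma 3.1. Put $F=\Phi^{-1}K$ and $E=\Phi^{-1}Q$. Then there are $r\ge0$ and $D\in\operatorname{NS}(X)$, with $D^2=2r(r+1)$, such that*
$$\operatorname{ch}F=(r+1,-D,r),\qquad\operatorname{ch}E=(r,-D,r+1),$$
$$\operatorname{rk}Q=\rho\,\big(r\chi(\xi)-D\cdot\xi+r+1\big).$$

*Proof.* We have $\operatorname{ch}F-\operatorname{ch}E=(1,0,-1)$. Write $\operatorname{ch}F=(a,-D,r)$. The equalities $\chi(F,F)=\chi(E,E)=0$ give $D^2=2ar=2(a-1)(r+1)$, so $a=r+1$.

Since $\mu(W)-\mu(K)$ is Kähler, $a=\chi(F,\mathbb C_o)=\chi(K,W)>0$. Finally, $\operatorname{rk}Q=\chi(X,E\otimes G)$. ∎

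**Proposition 3.3.** *If the kernel and cokernel of $\operatorname{ev}$ both have positive rank, then $m_\xi(r,D)<1$ for some Pell pair.*

*Proof.* Apply Lemmas 3.1 and 3.2 to $f$. We obtain a triangle $F\to\mathcal I_o\to E[-1]$ with $e(F)=e(E)=2$.

Every nonzero sheaf on $X$ has $e\ge2$, because the Fourier–Mukai transform of a sufficiently ample twist is a nonzero bundle. So (3.1) gives $F=F_0[i]$ and $E[-1]=E_0[j]$ for nonzero sheaves $F_0,E_0$.

Since $\Phi F$ and $\Phi E$ are bundles, $H^i(F_0\otimes G)$ and $H^{j+1}(E_0\otimes G)$ are nonzero. In particular $i\ge0$. The long exact sequence of cohomology sheaves now forces $i=0$ and $j\in\{0,1\}$.

If $j=0$, we have $0\to F_0\to\mathcal I_o\to E_0\to0$. Then $F_0$ is minimal of rank one, hence a line bundle. So $r=0$ and $D$ is effective and nonzero. The inequality $\operatorname{rk}Q>0$ says that $D\cdot\xi<1$.

If $j=1$, we have $0\to E_0\to F_0\to\mathcal I_o\to0$. Then $F_0$ is minimal, hence locally free. So $E_0$ is minimal of rank $r\ge1$ and slope $-D/r$. Since $H^2(E_0\otimes G)\ne0$, the class $D/r-\xi$ is nef. It is Kähler because $r\rho\,\chi(D/r-\xi)=\operatorname{rk}Q>0$. ∎

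**Proof of Theorem A.** Let $t>0$ be rational. If $t\,m(n)>1$, then $\chi(tn)>1$, so $\operatorname{ev}$ has a nonzero kernel. By Proposition 3.3 it is generically surjective, and $h^1_{\mathcal I_o,n}(t)=0$.

If $t\,m(n)<1$, apply Proposition 2.4 to $n/m(n)$. Lemma 2.1(2) and (2.2) then give $h^1_{\mathcal I_o,n}(t)>0$. ∎

**Proof of Corollary D.** Put $d=\chi(n)$. If $d$ is not a square, Pell's equation supplies a pair $(r,yn)$ with $m_n(r,yn)<\sqrt d$. So an irrational threshold requires a nonsquare $\delta$ in (1.3). This $\delta$ is a square modulo $8d$. For $d\le12$, this forces $\delta=8$ and $9\le d\le12$. But $8$ is not a square modulo $3$, $5$ or $11$.

Every even lattice of signature $(1,1)$ is the Néron–Severi lattice of an abelian surface [Mo]. Take $\operatorname{NS}(X)=\mathbb Zn\oplus\mathbb ZD$ with $n$ ample, $n^2=26$, $n\cdot D=18$ and $D^2=12$. The pair $(2,D)$ has value $x_*=3+1/\sqrt3$. Every pair satisfying (1.3) has $\delta\in\{0,12\}$.

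If $\delta=0$, its value is at least $18/5>x_*$, since the minimal solution of $x^2-52y^2=1$ is $(649,90)$. If $\delta=12$, then $r\ge2$, and its value $x$ satisfies
$$(r+1)(13-x^2)=13-\sqrt{12}\,x.$$
For $0\le x<x_*$, the left side is larger than the right. Hence $\beta=1/x_*=(9-\sqrt3)/26$. ∎

## 4. The determinant at volume one

We now fix the oriented lattice $\Lambda$ and let the complex structure vary. For a form $\theta$ with $\theta^2=2$, let $\mathfrak S_\theta$ be the space of complex structures for which $\theta$ is Kähler. A real symplectic basis identifies $\mathfrak S_\theta$ with the Siegel half-space. We call the resulting matrix $Z$ a *Siegel coordinate*.

For a real class $D\notin\mathbb R\theta$, let $H_D\subset\mathfrak S_\theta$ be the locus where $D$ has type $(1,1)$. It is either empty or a smooth connected hypersurface. Its equation $D\cdot(dz_1\wedge dz_2)=0$ is a polynomial of degree at most two in $Z$. At a point of $H_D$, the differential of this equation is the pairing with $D$ on primitive $(1,1)$-classes, so it is nonzero.

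In the rest of this section, $\theta$ is rational. Then $\theta=l/\rho$ with $l$ of type $(1,\rho^2)$, and $\operatorname{ch}G=(\rho,l,\rho)$. Put
$$q_\theta(r,D)=2r+1-D\cdot\theta,$$
$$\mathcal P(\theta)=\{(r,D)\in\mathbb Z_{\ge0}\times H^2(X,\mathbb Z):D^2=2r(r+1),\ 0<q_\theta(r,D)<1\}.$$
For such a pair, $D\notin\mathbb R\theta$. Otherwise $r(r+1)$ would be a rational square, giving $r=0$, $D=0$ and $q_\theta=1$.

**Proposition 4.1.** *In any Siegel coordinate there is a holomorphic function $c\not\equiv0$ on $\mathfrak S_\theta$ such that*
$$\int_X\det B=(\det\operatorname{Im}Z)^{(\rho-1)/2}|c(Z)|^2,\tag{4.1}$$
$$\operatorname{div}c\le\rho\sum_{(r,D)\in\mathcal P(\theta)}q_\theta(r,D)\,H_D.\tag{4.2}$$

*Proof.* **Step 1: the function $c$.** A change of Siegel coordinate multiplies $\det\operatorname{Im}Z$ by the squared modulus of a nowhere vanishing holomorphic function. So it suffices to treat one coordinate $\tau$. Put $T=\operatorname{Im}\tau$ and $\mathbf e(t)=e^{2\pi it}$. We choose $\tau$ so that
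$$\Lambda=\tau(\rho\mathbb Z\oplus\mathbb Z)+(\mathbb Z\oplus\rho^{-1}\mathbb Z)\subset\mathbb C^2$$
and $\theta$ has Hermitian matrix $T^{-1}$.

Take for $G$ the bundle whose sections are the vectors $(F_k)_{k\in\mathbb Z/\rho}$ satisfying
$$F_k(x+\tau a+b)=\mathbf e(-\tfrac12a\cdot\tau a-a\cdot x+kb_2)\,F_{k+a_2}(x)\qquad(\tau a+b\in\Lambda).$$
At $x=y+\tau w$, with $y,w$ real, the metric is $\sum|F_k|^2e^{-2\pi w\cdot Tw}$. Multiplication by $e^{\pi x\cdot T^{-1}x/2}$ converts this to the description in §2.

The $\rho$ rows of the matrix
$$M_{jk}(x)=\sum_{\substack{v\in\mathbb Z^2\\ v\equiv(j,k)\bmod\rho}}\mathbf e(\tfrac12v\cdot\tau v+v\cdot x)$$
are sections of $G$. Integrating first in $y$ and then in $w$ shows that they are orthogonal, each of squared norm $\rho^{-1}\det(2T)^{-1/2}$. So they form a basis of $H^0(G)$.

Translation by $e_i/\rho$ rescales the rows or columns of $M$. Translation by $\tau e_i$ permutes them cyclically, up to a common factor. Hence
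$$\det M(x+e_i/\rho)=(-1)^{\rho-1}\det M(x),$$
$$\det M(x+\tau e_i)=(-1)^{\rho-1}\mathbf e(-\tfrac12\rho\tau_{ii}-\rho x_i)\det M(x).$$
Comparing Fourier coefficients gives $\det M=c(\tau)\,\Theta$, with $c$ holomorphic and
$$\Theta=\sum_{v\in\mathbb Z^2+\epsilon}\mathbf e\big(\tfrac12\rho\,v\cdot\tau v+v\cdot(\rho x+\epsilon)\big),\qquad\epsilon=\tfrac{\rho-1}2(1,1).$$
The same integration gives $\int_X|\Theta|^2e^{-2\pi\rho\,w\cdot Tw}=\det(2\rho T)^{-1/2}$. This proves (4.1), after rescaling $c$ by a constant.

**Step 2: the zero set.** If $c(\tau)=0$, the kernel and cokernel of $\operatorname{ev}$ have the same rank, strictly between $0$ and $\rho$. Lemma 3.2 gives $(r,D)\in\mathcal P(\theta)$ with $\tau\in H_D$. There are countably many such hypersurfaces. So $c\not\equiv0$, and each component of its zero set is some $H_{D_0}$.

Choose a very general point of this component. There $\operatorname{NS}(X)_{\mathbb Q}=\mathbb Q\theta+\mathbb QD_0$. Take a disc through this point, transverse to $H_{D_0}$, with coordinate $t$. The multiplicity of the component is $\operatorname{ord}_{t=0}c$.

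**Step 3: the multiplicity.** The lattice $\Lambda+\Lambda^\vee$ does not depend on $t$. Thus $Y$ and $f$ extend to a holomorphic family $\tilde f:\mathcal U\to\mathcal W$, given locally by $M$.

Let $K_i\subset U$ consist of the restrictions to $t=0$ of local sections $s$ with $\tilde f(s)\in t^i\mathcal W$. Put $Q_0=W$. Inductively, $s\mapsto t^{-i}\tilde f(s)$ defines maps
$$f_i:K_i\to Q_i,\qquad f_0=f,\qquad K_{i+1}=\ker f_i,\qquad Q_{i+1}:=\operatorname{coker}f_i.$$
The sheaves $K_i,Q_i$ have a common rank $k_i$. If $f_0,\dots,f_{i-1}$ have constant rank, local row and column operations put $\tilde f$ in the form
$$\operatorname{diag}(I,\ tI,\ \dots,\ t^{i-1}I,\ t^if'),\qquad f'|_{t=0}=f_i.\tag{4.3}$$

*Claim: if $i\ge1$ and $(K_j,Q_j)$ is basic for all $j\le i$, then $f_i\ne0$.*

The preceding maps have locally free cokernels, so (4.3) applies. Suppose $f_i=0$. Then, by (4.3), the image of $\{s:\tilde f(s)\in t^{i+1}\mathcal W\}$ in $\mathcal U/t^2\mathcal U$ is a subbundle extending $K_i$. So the untwisted line bundle $\det(K_i^\vee\otimes U)$ extends to first order, and its class remains of type $(1,1)$ to first order.

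Identify the rational cohomology of $X$ and $Y$ through the isogeny. By transversality, $\mu(K_i)-\mu(U)=-a\theta$ for some $a\in\mathbb Q$. Put $q=k_i/\rho$, which lies in $(0,1)$. Since $\mu(W)-\mu(U)=\theta$, the identity $\operatorname{ch}Q_i-\operatorname{ch}K_i=\operatorname{ch}W-\operatorname{ch}U$ gives
$$\mu(Q_i)-\mu(U)=(q^{-1}-a)\theta,\qquad q\big((q^{-1}-a)^2-a^2\big)=1.$$
Thus $a=(1-q)/(2q)$, and
$$\chi(K_i,U)=qa^2\chi(U,W)=\frac{(1-q)^2}{4q}.$$
This is an integer, so $q+q^{-1}\in\mathbb Z$. That is impossible for rational $q\in(0,1)$. The claim follows.

By the claim and Lemma 3.1, we obtain basic pairs of ranks $\rho>k_1>\dots>k_p>0$, ending when $f_p$ is generically bijective. Evaluating (4.3) at a general point gives
$$\operatorname{ord}_{t=0}c=k_1+\dots+k_p.$$
By Lemma 3.2, $k_i=\rho\,q_\theta(r_i,D_i)$ for pairs $(r_i,D_i)\in\mathcal P(\theta)$. These pairs are distinct because the $k_i$ are. Each $D_i$ lies in $\mathbb Q\theta+\mathbb QD_0$, so $H_{D_i}=H_{D_0}$. This proves (4.2). ∎

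We also need a lower bound at one point, independent of $\rho$.

**Lemma 4.2.** *Suppose $(X,\theta)$ has volume $1$ and contains an elliptic curve $V_1/\Lambda_1$ of area $1$. Let $\Lambda_2$ be the projection of $\Lambda$ to $V_2=V_1^\perp$. Then $L(J,\theta)\ge-C$, where $C$ depends only on an upper bound for the diameters of the tori $V_i/\Lambda_i$.*

*Proof.* Both $\Lambda_i$ have covolume $1$. Let $L_i$ be their one-dimensional invariants. In dimension one, $\rho=1$ and $\int B=1$, so Lemma 2.3 bounds $L_i$ below. We show that $L=L_1+L_2$.

Write the Fock representation of $V$ as $\varpi=\varpi_1\otimes\varpi_2$ on $\mathcal F_1\otimes\mathcal F_2$, with vacuum vector $g_1\otimes g_2$. Choose $h_i$ such that $\varpi_i(\Lambda_i)h_i$ is an orthonormal basis of $\mathcal F_i$. In a suitable Schrödinger model, the indicator of $[0,1]$ works. Put $h=h_1\otimes h_2$. Then $\varpi(\Lambda)h$ is an orthonormal basis, so $a\mapsto\langle ah,h\rangle$ is a faithful trace on the commutant of $\varpi(\Lambda)$.

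Define bounded operators by
$$T_i\varpi_i(\lambda)h_i=\varpi_i(\lambda)g_i\quad(\lambda\in\Lambda_i),\qquad S_1\varpi(\lambda)h=\varpi(\lambda)(g_1\otimes h_2)\quad(\lambda\in\Lambda),$$
and put $S_2=1\otimes T_2$. The operator $S_1$ is block diagonal for the decomposition $\bigoplus_{\lambda\in\Lambda_2}\mathcal F_1\otimes\varpi_2(\lambda)h_2$. Its blocks are unitarily equivalent to $T_1$, and its block at $\lambda=0$ is $T_1$.

Both $S_i$ lie in the commutant. The spectral measure of $S_i^*S_i$ at $h$ equals that of $T_i^*T_i$ at $h_i$. Also, $S_2S_1$ sends $\varpi(\lambda)h$ to $\varpi(\lambda)(g_1\otimes g_2)$. The Fuglede–Kadison determinants of $S_1$, $S_2$ and $S_2S_1$ are therefore $e^{L_1/2}$, $e^{L_2/2}$ and $e^{L/2}$. This determinant is multiplicative on a finite von Neumann algebra [FK, HS]. ∎

## 5. Choosing a class of volume one

Return to the fixed torus $X$. Fix any norm on $H^2(X,\mathbb R)$.

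**Lemma 5.1.** *If $m(\omega)>1$, there is a Kähler class $\theta$ with $\theta^2=2$ and the following properties.*

1. *The class $\omega-\theta$ is Kähler.*
2. *$D\cdot\theta\ge2r+1$ for every Pell pair $(r,D)$.*
3. *$\theta(\lambda_1,\lambda_2)=1$ for some basis $\lambda_1,\dots,\lambda_4$ of $\Lambda$.*
4. *For each $C>0$, only finitely many $(s,A)\in\mathbb Z_{>0}\times H^2(X,\mathbb Z)$ satisfy both $\|A-s\theta\|\le C$ and $|A\cdot\theta-2s|\le s^{-4}$.*

*Proof.* The Kähler classes of square $2$ form a hyperbolic $3$-space. Condition (1) defines an open ball $\Omega$ in it, which is nonempty because $\chi(\omega)>1$. Each Pell pair defines an open set
$$\mathfrak B(r,D)=\{\theta:D\cdot\theta<2r+1\}.$$
This is a ball of radius $\frac12\log(1+1/r)$, or a horoball if $r=0$. Call these sets *Pell balls*.

*No Pell ball contains $\Omega$.* Use the notation of (1.1), and put $y=\chi d_2>r+1$. In a basis diagonalizing $D$ and $\omega$, take the class $\theta_*$ with eigenvalues $(1,1/\chi)$ relative to $\omega$. It lies in $\overline\Omega$, and
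$$D\cdot\theta_*=d_1+\chi d_2=\frac{r(r+1)}y+y>2r+1.$$

*The boundaries of the balls of two distinct pairs share at most one point.* Give $\mathbb R\oplus H^{1,1}(X,\mathbb R)$ the form $(a,\eta)^2=\eta^2-2a^2$, of signature $(1,4)$. The vector $v=(2r+1,2D)$ has square $-2$, and $\theta\in\partial\mathfrak B(r,D)$ means that $v$ is orthogonal to the null vector $(1,\theta)$.

Two such vectors satisfy $v\cdot v'\equiv2\pmod4$. If both are orthogonal to two independent null vectors, they lie in a negative definite subspace. The Cauchy–Schwarz inequality then gives $v=v'$.

*The set $\Omega$ contains a connected open piece $S$ of a sphere or horosphere that meets no Pell ball.* This is clear if $\Omega$ meets no Pell ball. Otherwise it meets a maximal one, $\mathfrak B$. Indeed, each Pell ball lies in only finitely many others: the radii tend to $0$ as $r\to\infty$, and for fixed $r$ only finitely many contain a given point.

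Since $\Omega\not\subset\mathfrak B$, the set $\Omega$ meets $\partial\mathfrak B$. Suppose $\partial\mathfrak B$ met another Pell ball $\mathfrak B'$. As $\partial\mathfrak B$ minus a point is connected, we would have $\partial\mathfrak B\subset\overline{\mathfrak B'}$. Convexity would give $\mathfrak B\subset\mathfrak B'$, contrary to maximality. So we can take $S\subset\Omega\cap\partial\mathfrak B$.

*Condition (3).* Choose distinct $\theta_1,\theta_2\in S$. Their orthogonal complement in $H^2(X,\mathbb R)$ has signature $(2,2)$. So some real isotropic class $\zeta$ satisfies $\zeta\cdot\theta_1<0<\zeta\cdot\theta_2$. Rational isotropic directions are dense. Taking a long primitive integral isotropic vector in a nearby direction, we may assume $\zeta\cdot\theta_1<1<\zeta\cdot\theta_2$.

The hyperplane $\zeta\cdot\theta=1$ then cuts $S$ transversally, and the intersection contains a compact regular embedded arc $\theta(t)$. Since $\zeta$ is primitive and isotropic, it is Poincaré dual to $\lambda_1\wedge\lambda_2$ for some basis of $\Lambda$. So (1)–(3) hold along the arc.

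*Condition (4).* Fix $C$. For a given $s$, only $O(s)$ integral classes $A$ lie within $C$ of the curve $s\theta(t)$. For each of them, the relevant $t$ lie in an interval of length $O(1/s)$. On that interval,
$$\frac{d^2}{dt^2}(A\cdot\theta(t))=s\,\theta\cdot\theta''+O(1)=-s\,(\theta')^2+O(1).$$
Here $(\theta')^2<0$ by the Hodge index theorem. For large $s$, the set where $|A\cdot\theta(t)-2s|\le s^{-4}$ therefore has measure $O(s^{-5/2})$ in this interval. Since $\sum s\cdot s^{-5/2}<\infty$, the Borel–Cantelli lemma gives (4) for almost every $t$, simultaneously for all integers $C$. ∎

## 6. Proof of Theorem B

Necessity is Proposition 2.4. For sufficiency, suppose that $m(\omega)>1$ but $\Gamma_\omega$ is not invertible. Take $\theta$ from Lemma 5.1. By Lemma 2.1(2),
$$\kappa:=\nu_\theta(\{0\})>0.$$
We will show that this forces a logarithmic singularity of $L$, and that the determinants of rational approximations have too few zeros to produce one.

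### Step 1: rational approximations

We may take the basis in Lemma 5.1(3) to be oriented. In this basis,
$$\chi(\theta)=\theta_{12}\theta_{34}-\theta_{13}\theta_{24}+\theta_{14}\theta_{23},\qquad\theta_{12}=1.$$
Round $\theta_{13},\theta_{14},\theta_{23},\theta_{24}$ to multiples of $1/N$, keep $\theta_{12}=1$, and solve $\chi=1$ for $\theta_{34}$. This gives forms $\theta_N$ with
$$\theta_N^2=2,\qquad N^2\theta_N\text{ integral},\qquad\|\theta_N-\theta\|=O(1/N).$$

Let $V_1=\mathbb R\lambda_1+\mathbb R\lambda_2$. Let $g_N\in GL_{\mathbb R}(V)$ be the identity on $V_1$ and on $V/V_1$, and let it carry the $\theta_N$-orthogonal complement of $V_1$ to the $\theta$-orthogonal complement. Then $g_N^*\theta=\theta_N$ and $g_N\to\mathrm{id}$. Use $g_N$ to identify $\mathfrak S_{\theta_N}$ with $\mathfrak S_\theta$, and fix a Siegel coordinate on the latter.

Let $Z_0$ be the complex structure of $X$. Choose $Z_1\ne Z_0$ for which $V_1$ is a complex line, and put $Z(z)=Z_0+z(Z_1-Z_0)$. The Siegel half-space is convex. So some connected open neighbourhood $\mathcal D\subset\mathbb C$ of $[0,1]$ has relatively compact image in it.

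Let $\rho_N$ and $c_N$ be given by Proposition 4.1 for $\theta_N$, and define the subharmonic functions
$$v_N(z)=\frac2{\rho_N}\log|c_N(Z(z))|.$$
By (4.1) and Lemma 2.3,
$$v_N(z)=L(Z(z),\theta_N)+O(1),\tag{6.1}$$
uniformly in $N$ and $z\in\mathcal D$. Thus the $v_N$ are uniformly bounded above. By Lemma 4.2, the values $v_N(1)$ are uniformly bounded below.

Such a family of subharmonic functions is bounded in $L^1_{\rm loc}(\mathcal D)$ [H, Theorem 4.1.9]. Let $\bar v_N(a)$ be the mean of $v_N$ on $|z|=a$. Circle means dominate disc means, so
$$\inf_N\bar v_N(a)>-\infty\quad\text{for each small }a>0.\tag{6.2}$$

### Step 2: the kernel forces a singularity

Let $\Gamma(z)$ be the Gram operator of $(Z(z),\theta)$. These operators all lie in $\mathcal A_\theta$, and $\|\Gamma(z)-\Gamma(0)\|\le C|z|$ for some $C$.

The spectral subspace of $\Gamma(z)$ for $(C|z|,\infty)$ meets $\ker\Gamma(0)$ trivially, so its projection has trace at most $1-\kappa$. Hence $L(Z(z),\theta)\le\kappa\log|z|+O(1)$ for small $z$. Upper semicontinuity of $L$, (6.1) and Fatou's lemma now give
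$$\limsup_{N\to\infty}\bar v_N(a)\le\kappa\log a+O(1)\qquad(a\to0).\tag{6.3}$$

### Step 3: there are few zeros near the origin

*Claim. For every $\varepsilon>0$ there is $a_0>0$ such that, for all large $N$,*
$$\sum q_{\theta_N}(r,D)\le\varepsilon,\tag{6.4}$$
*where the sum is over the pairs in $\mathcal P(\theta_N)$ for which $H_D$ meets $Z(\{|z|\le a_0\})$.*

Consider first all pairs in $\mathcal P(\theta_N)$ for which $H_D$ meets $Z(\mathcal D)$, and write $q=q_{\theta_N}(r,D)$. At a point of intersection, the eigenvalues of $D$ relative to $\theta_N$ are the roots of
$$p(x)=(x-r)(x-r-1)+qx.$$
They are real, with positive sum and nonnegative product. So they are nonnegative, and the form of $p$ places them in $[r,r+1]$. The complex structures involved lie in a compact set. We deduce
$$\|D-r\theta_N\|\le C_0,\qquad qr=p(r)\le1,\qquad r\le N^2,\tag{6.5}$$
with $C_0$ independent of $N$. The last inequality uses $q\in N^{-2}\mathbb Z_{>0}$.

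*Large $r$.* Let $R\le N^2$. Take two such pairs with $R\le r'<r<2R$ and $s:=r-r'\le R^{1/20}$. Put $A=D-D'$. By (6.5), $\|A-s\theta_N\|\le2C_0$ and $|A\cdot\theta_N-2s|=|q-q'|\le1/R$. Since $N\ge R^{1/2}$,
$$\|A-s\theta\|=O(1),\qquad|A\cdot\theta-2s|\le\frac1R+O\Big(\frac sN\Big)=O(R^{-9/20}).$$
For large $R$, the last quantity is at most $R^{-1/5}\le s^{-4}$. By Lemma 5.1(4), $s$ is then bounded independently of $R$ and $N$.

So each subinterval of $[R,2R)$ of length $R^{1/20}$ contains $O(1)$ values of $r$. By (6.5), each $r$ occurs with $O(1)$ classes $D$. Since $q\le1/R$, the range $R\le r<2R$ contributes $O(R^{-1/20})$. Summing over dyadic ranges, we find $R_0$, independent of $N$, such that the pairs with $r\ge R_0$ contribute at most $\varepsilon/2$.

*Small $r$.* By (6.5), the pairs with $r<R_0$ belong to a finite set independent of $N$. Discard those that occur for only finitely many $N$.

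If $D$ is not of type $(1,1)$ on $X$, then $H_D$ misses $Z(\{|z|\le a_0\})$ for small $a_0$ and large $N$.

If $D$ is of type $(1,1)$ on $X$, then $D\ne0$, $D^2\ge0$ and $D\cdot\theta\ge0$. So $(r,D)$ is a Pell pair, and Lemma 5.1(2) gives $\lim_Nq_{\theta_N}(r,D)\le0$. These finitely many pairs contribute $o(1)$. This proves the claim.

### Step 4: the contradiction

Take $\varepsilon=\kappa/8$. Since $c_N(Z_1)\ne0$, no component of $\operatorname{div}c_N$ contains the line $Z(z)$. Each component has an equation of degree at most two, so it meets the line at most twice, counted with multiplicity.

By (4.2) and (6.4), the function $c_N(Z(z))$ has at most $2\rho_N\varepsilon$ zeros in $|z|\le a_0$ for large $N$. Jensen's formula gives
$$\bar v_N(a)\ge\bar v_N(a_0)-4\varepsilon\log(a_0/a)\qquad(0<a<a_0).$$
By (6.2), it follows that
$$\liminf_{N\to\infty}\bar v_N(a)\ge\frac\kappa2\log a-O(1).$$
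This contradicts (6.3) as $a\to0$. Hence $\Gamma_\omega$ is invertible. ∎
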